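# Local eigenvalue limits of the general deformed Ginibre ensemble

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X_n=A_n+H_n$, where $H_n$ is a complex Ginibre matrix and $A_n$ is deterministic. We determine all microscopic limits of the spectrum of $X_n$. Nothing is assumed about $A_n$, and the point of observation and the scale may depend on $n$, provided that bounded windows contain a bounded mean number of eigenvalues. Every limit belongs to one of three explicit families, parametrized by meromorphic functions with Hilbert–Schmidt values, and every member of these families occurs. We also give a deterministic sufficient condition for convergence to a given member. The proof combines supersymmetric integration with a compactness argument.

## 1 Introduction

### 1.1 General information

Throughout, $G$ is a square matrix with i.i.d. standard complex Gaussian entries, $H_n=n^{-1/2}G$, and
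$$X_n=A_n+H_n .$$
Since $A_n$ is arbitrary, this includes Gaussian perturbations of every size.

The global eigenvalue distribution of $X_n$ is well understood [Sn, TV, Zho]. Sarapin [Sa] derived its density by supersymmetric integration and estimated the rate of convergence. The next question is what the spectrum can look like on the scale of individual eigenvalues.

Answers have been obtained one regime at a time.

- In the bulk, Ginibre statistics were found in [MO, ASS, Zha]. Osman [Os] reached noise of variance $n^{-2+\epsilon}$ per entry, assuming bounds on long products of resolvents.
- Sharp edges are treated in [CCEJ].
- Liu and Zhang [LZ1] discovered new statistics at critical edges. Cipolloni, Erdős and Ji [CEJ] proved their universality for normal $A_n$ with bounded norm and inverse. They left the non-normal case open.
- Further processes appear at the transition for finite-rank deformations [LZ2] and for outliers [BC].
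- Weakly perturbed non-normal operators lead to zeros of Gaussian analytic functions and of random determinants [NV, BZ].

Each of these works starts from hypotheses which select a particular limit. Here we make no hypothesis on $A_n$ and find the list of all limits.

The form of the answer is modelled on the Pickrell–Olshanski–Vershik description of ergodic unitarily invariant measures [Pi, OV]. A limit consists of a compact operator, which records individually visible directions, and a quadratic term, which records the joint effect of many small ones. In our problem both depend analytically on the spectral parameter. We use supersymmetry for ratios of Hermitized determinants, following [FS, SS, Sa, ASS].

### 1.2 Basic notations and main results

Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $X_n$. For $z_n\in\mathbb C$ and $\varepsilon_n>0$ put
$$\Xi_n=\sum_j\delta_{(\lambda_j-z_n)/\varepsilon_n}.$$
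Point processes converge in law with respect to the vague topology. We write $\|\cdot\|,\|\cdot\|_1,\|\cdot\|_2$ for the operator, trace and Hilbert–Schmidt (HS) norms, and $\mathrm{tr}_n=n^{-1}\mathrm{Tr}$. Matrices are regarded as operators on $\ell^2$. For $0\le a\le1$ we write $\mathsf c=\sqrt a$ and $\mathsf s=\sqrt{1-a}$.

**Curves and models.** A *curve* is a pair $(g,b)$ such that $g\not\equiv0$ is entire with zero set $Z$, the function $b$ is HS-valued and holomorphic on $\mathbb C\setminus Z$, and
$$D=|g|^2\det(1+b^*b)$$
is bounded on bounded sets. The product of $g$ and any minor of $b$ is then entire, and $D$ is the sum of the squared moduli of these products.

A *model* consists of a number $\tau\ge1$, a matrix $0\le a\le1$, and a curve whose values $b(\zeta)$ are matrices of the same size. It defines a random entire function
$$f=g\det\big(P+\tau^{-1/2}GQ\big),\qquad P=\mathsf s+\mathsf c\,b,\quad Q=\mathsf c-\mathsf s\,b, \tag{1.1}$$
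and the quantities
$$\kappa=1+\mathrm{Tr}\,a^2,\qquad \beta=\mathrm{Tr}\,a-\tau,\qquad \ell(\zeta)=\mathrm{Tr}\,\mathsf{cs}\,b(\zeta).$$
The law of the zeros of $f$ does not change if $a,b$ are conjugated by a unitary matrix, or if $g$ is multiplied by an entire function without zeros.

The process $\Xi_n$ has the law of the zeros of a model, for any $\tau\ge1$ and $\zeta_0\in\mathbb C$. Indeed, put $B(\zeta)=\sqrt{n/\tau}\,(A_n-z_n-\varepsilon_n\zeta)$. Multiply $B$ on both sides by constant unitaries so that $B(\zeta_0)\ge0$, and take
$$a=(1+B(\zeta_0)^2)^{-1},\qquad g=\det(\mathsf c+\mathsf sB),\qquad b=(\mathsf cB-\mathsf s)(\mathsf c+\mathsf sB)^{-1}. \tag{1.2}$$
Then $f=\det(B+\tau^{-1/2}G)$ and $b(\zeta_0)=0$.

**Symbols.** A *symbol* $\sigma$ contains a curve $(g,b)$ and a kernel $k(\zeta,\omega)=\sum_{j\ge1}h_j(\zeta)\overline{h_j(\omega)}$, where the $h_j$ are entire and the series converges locally uniformly. There are three types.

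- **(B) Bulk type.** There are no other parameters.
- **(E) Edge type.** In addition there are an HS operator $0\le a\le1$, numbers $\beta\in\mathbb R$ and $\gamma\ge0$, and a meromorphic function $\ell$. We require that $\gamma>0$ or $\mathrm{Tr}\,a=\infty$. The principal parts of $\ell$ are obtained from those of $b$ by applying $\mathrm{Tr}(\mathsf{cs}\,\cdot)$. (The latter have finite rank by Lemma 4.3.)
- **(O) Outlier type.** The parameters are as in (E), but $\gamma=0$, $\mathrm{Tr}\,a<\infty$, $k=0$, $\ell=\mathrm{Tr}\,\mathsf{cs}\,b$ and $\beta\le\mathrm{Tr}\,a-1$.

A sequence of models *converges to* $\sigma$ if $g_n\to g$ locally uniformly in $\mathbb C$, and the following holds locally uniformly off $Z$. In all cases $\|b_n-b\|\to0$. For type (B),
$$\kappa_n\to\infty,\quad \beta_n=O(\sqrt{\kappa_n}),\quad \mathrm{Tr}\,b_n(\omega)^*b_n(\zeta)+\frac{\ell_n(\zeta)\overline{\ell_n(\omega)}}{\kappa_n}\to \mathrm{Tr}\,b(\omega)^*b(\zeta)+k(\zeta,\omega). \tag{1.3}$$
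For types (E) and (O),
$$\begin{gathered}\|a_n-a\|\to0,\quad \mathrm{Tr}\,a_n^2\to\mathrm{Tr}\,a^2+\gamma,\quad \beta_n\to\beta,\quad \ell_n\to\ell,\\ \mathrm{Tr}\,b_n(\omega)^*b_n(\zeta)\to \mathrm{Tr}\,b(\omega)^*b(\zeta)+k(\zeta,\omega).\end{gathered} \tag{1.4}$$

**Theorem 1.1.** *To each symbol $\sigma$ there corresponds a point process $\Xi_\sigma$ with the following property. Whenever a sequence of models converges to $\sigma$, their zeros converge in law to $\Xi_\sigma$, and the mean number of zeros in each compact set stays bounded.*

Our main result says that these processes are exactly the local limits of the deformed Ginibre ensemble.

**Theorem 1.2.** *(i) Let $A_n,z_n,\varepsilon_n$ be arbitrary, subject only to*
$$\sup_n\mathbb E\,\Xi_n(K)<\infty\quad\text{for every compact }K\subset\mathbb C. \tag{1.5}$$
*Then every subsequence of $(\Xi_n)$ has a further subsequence which converges in law to $\Xi_\sigma$ for some symbol $\sigma$.*

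*(ii) For every symbol $\sigma$ there are $A_n,z_n,\varepsilon_n$, with $n\to\infty$ along a subsequence, such that (1.5) holds and $\Xi_n\to\Xi_\sigma$ in law.*

**Corollary 1.3.** *Let $\mathbf F$ be an $m\times m$ matrix of independent copies of a nonzero centred Gaussian entire function, $m\ge1$. Then the zero process of $\det\mathbf F$ is a local limit of the deformed Ginibre ensemble.*

Zeros of such determinants were studied by Krishnapur [Kr].

**Remark 1.1.** The law of $\Xi_\sigma$ is described in two ways. Formulas (2.2), (6.3) and (6.4) determine it through finite-dimensional superintegrals. Subsection 7.2 presents it as the limit of explicit block matrices. The infinite Ginibre process is the bulk symbol $g=1$, $b=0$, $k=\zeta\bar\omega$; see Section 8.

**Remark 1.2.** Condition (1.5) is what we mean by a microscopic scale. We do not claim that different symbols always give different processes. The noise is complex Gaussian throughout.

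Section 2 reduces Theorem 1.1 to four estimates, which are proved in Sections 3–6. Section 7 contains the proof of Theorem 1.2, and Section 8 gives examples.

## 2 Strategy for computation of the limiting process

The eigenvalues are the zeros of a bounded observable. For a model put $X=P+\tau^{-1/2}GQ$ and
$$N=e^{1/\tau}|g|^2\det(X^*X+\tau^{-2}Q^*Q),\qquad W=|f|^2/N\in[0,1].$$
By the Cauchy–Binet formula, $\log N$ and $\log D$ are subharmonic on $\mathbb C$.

**Proposition 2.1.** *Let a sequence of models converge to $\sigma$, let $K$ be compact and $r\ge1$. For large $n$ and all $\zeta,\omega\in K$ which are not zeros of $g_n$,*

*(a) $\big|\mathbb E\log|f_n(\zeta)|^2+\tau_n-\log D_n(\zeta)\big|\le C$;*

*(b) $\mathbb E\log(1/W_n(\zeta))\le C$;*

*(c) $\displaystyle\mathbb E\Big(\frac{|f_n(\zeta)|^2}{D_n(\zeta)}\cdot\frac{D_n(\omega)}{N_n(\omega)}\Big)^r\le C$.*

*Moreover, (d) for $\zeta_1,\dots,\zeta_r\notin Z$ the moments $\mathbb E\prod_jW_n(\zeta_j)$ have a limit which depends only on $\sigma$ and the points.*

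*Proof of Theorem 1.1.* Every symbol is a limit of models, by Subsection 7.2. It is therefore enough to show that all subsequential limits of the zero processes have the same law, determined by $\sigma$.

Off $Z$ we have
$$D\le\liminf D_n\le\limsup D_n\le e^{k(\zeta,\zeta)}D, \tag{2.1}$$
because the regularized determinants $\det_2(1+b_n^*b_n)$ converge. By the maximum principle the $D_n$ are locally uniformly bounded. Hence $\log D_n$ is bounded in $L^1_{\rm loc}$, and (a) gives the bound on the mean number of zeros.

Near any point $\zeta_*$ we have $D\asymp|\zeta-\zeta_*|^{2m}$ for an integer $m\ge0$. Let $\Xi^0$ be the deterministic measure with mass $m$ at $\zeta_*$.

Fix $\zeta_0\notin Z$ and put
$$F_n=f_n\sqrt{D_n(\zeta_0)/N_n(\zeta_0)},\qquad w_n=\log W_n,\qquad \psi_n=\log|F_n|^2-w_n .$$
By (c), $\mathbb E|F_n|^2\le CD_n$, so the entire functions $F_n$ are tight. By (b), $|F_n(\zeta_0)|^2=W_n(\zeta_0)D_n(\zeta_0)$ is bounded below in probability, and the local $L^1$ norms of $w_n$ are tight. Thus the subharmonic functions $\psi_n$ are tight in $L^1_{\rm loc}$.

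Pass to a subsequence and use Skorokhod's representation. Then $F_n\to F$ with $F(\zeta_0)\ne0$, and in $L^1_{\rm loc}$ we have $\psi_n\to\psi$ and $w_n\to w=\log|F|^2-\psi$. The zeros of $f_n$ converge to the zeros $\Xi$ of $F$. Put $\nu=\Delta\psi/4\pi$, so that $\Delta w/4\pi=\Xi-\nu$. Fatou's lemma and (2.1) give three facts.

1. $\mathbb E|F|^2\le CD$ locally. Hence $\Xi\ge\Xi^0$.
2. By (c) with $\zeta=\zeta_0$, almost surely $De^{-\psi}\in L^r_{\rm loc}$ for all $r$. Hence $\nu\{\zeta_*\}\le\Xi^0\{\zeta_*\}$ simultaneously for all $\zeta_*$.
3. By (b), $\mathbb E|w|$ is locally bounded. An atom of $\Delta w$ at $\zeta_*$ would force the averages of $|w|$ over small discs around $\zeta_*$ to diverge. Hence $\Xi\{\zeta_*\}=\nu\{\zeta_*\}$ almost surely, for each fixed $\zeta_*$.

Together these show that the atomic part of $\nu$ is $\Xi^0$. Therefore
$$\Xi=\Xi^0+\text{atomic part of }\frac{\Delta w}{4\pi}. \tag{2.2}$$
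Finally, $0\le e^w\le1$, and (d) determines all joint moments of integrals of $e^w$ against test functions. So the law of $w$, and with it the law of $\Xi$, depends only on $\sigma$. ∎

## 3 The mean logarithmic potential

We use the standard fact that $\mathbb E\log|\pi(G)|$ is continuous on the set of nonzero polynomials $\pi$ of bounded degree.

**Lemma 3.1.** *If $P^*P+Q^*Q>0$ and $\tau>0$, then*
$$0\le\mathbb E\log|\det(P+\tau^{-1/2}GQ)|^2-\sup_{t\ge0}\big[\log\det(P^*P+tQ^*Q)-\tau t\big]\le2 .$$

*Proof.* By continuity and scaling we may take $Q=1$, $\tau=1$ and $P$ invertible. Let $y=P^*P$ have eigenvalues $y_i$, and let $e_i$ be i.i.d. standard exponential variables. Put
$$L(t)=\log\det(y+t)-t,\qquad Y_t=\sum_i\frac{e_i}{y_i+t}.$$

*Step 1: an exact formula.* We use the Kac–Rice (partial Schur) formula, as in [FK]. It gives the mean eigenvalue density of $M=P^{-1}G$ at $\lambda$ as
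$$\frac{\pi^{n-1}}{(n-1)!}\,\mathbb E_\varphi\Big[p_{M\varphi}(\lambda\varphi)\,\mathbb E|\det(M_\perp-\lambda)|^2\Big].$$
Here $\varphi$ is uniform on the unit sphere, $p_{M\varphi}$ is the density of $M\varphi$, and $M_\perp$ is the compression of $M$ to $\varphi^\perp$. With $x=|\lambda|^2$, expansion in principal minors gives
$$\mathbb E|\det(M_\perp-\lambda)|^2=\int_0^\infty e^{-t}\det(x+ty^{-1})\,\varphi^*(x+ty^{-1})^{-1}\varphi\,dt .$$
Replace $t$ by $xt$. The mean density of the numbers $|\lambda|^2$ becomes
$$\frac{x^n}{(n-1)!}\int_0^\infty\det(y+t)\,\mathbb E_\varphi\Big[e^{-x\varphi^*(y+t)\varphi}\,\varphi^*\frac y{y+t}\varphi\Big]dt .$$
The integrand is a Gaussian integral over $\sqrt x\,\varphi$ with covariance $(y+t)^{-1}$, written in polar coordinates. Consequently
$$\mathbb E\sum_\lambda h(|\lambda|^2)=\mathbb E\int_0^\infty h(Y_t)\,(tY_t)'\,dt .$$
Averaging over the phase of $G$ gives $\mathbb E\log|\det(1+M)|^2=\mathbb E\sum\log^+|\lambda|^2$. Take $h=\log^+$ and integrate by parts:
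$$\mathbb E\log|\det(P+G)|^2=L(0)+\int_0^\infty\mathbb E(Y_t-1)_+\,dt .$$

*Step 2: comparison with the supremum.* We have $L'=\mathbb EY_t-1$ and $L''=-\mathrm{Var}\,Y_t$. Let $t_*$ maximize $L$. The difference in the lemma equals $\int_0^\infty\epsilon(t)\,dt\ge0$, where $\epsilon(t)=\mathbb E(1-Y_t)_+$ for $t<t_*$ and $\epsilon(t)=\mathbb E(Y_t-1)_+$ for $t>t_*$. The variance bound and the exponential Chebyshev inequality give
$$\epsilon(t)\le\tfrac12\sqrt{-L''(t)},\qquad \epsilon(t)\le\frac{e^{L(t)-L(t_*)}}{e\,|t-t_*|}.$$
On either side of $t_*$, let $l$ be the distance at which $L$ has dropped by $1$. On the left take $l=t_*$ if there is no such point. By concavity, $|L'|\le2/l$ at distance $l/2$. By the first bound and Cauchy–Schwarz, the distances below $l/2$ contribute at most $1/2$. By the second bound, the rest contributes at most $e^{-1}\big(\log2+\int_1^\infty e^{-x}dx/x\big)<1/2$. ∎

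## 4 Preparations for the saddle point method

### 4.1 Admissible points

At a point where $g\ne0$ put
$$u=(1+b^*b)^{-1/2},\quad v=bu,\quad p=Pu,\quad q=Qu,$$
so that $p^*p+q^*q=1$. Define the concave function
$$\phi(t)=\log\det\big(1+(t-1)q^*q\big)-\tau(t-1).$$
The point is *$M$-admissible*, for $M\ge2$, if
$$\|v\|_2\le M,\qquad |\beta|+|\mathrm{Tr}\,\mathsf{cs}\,v|\le M\sqrt\kappa, \tag{4.1}$$
$$\phi(t)\le M-t/M\quad\text{for all } t\ge0. \tag{4.2}$$
The bound $\|v\|_2\le M$ implies
$$\|1-u\|_1\le M^2,\quad\|q-\mathsf c\|_2\le2M,\quad \mathrm{Tr}\,q^*q-\tau=\beta-2\Re\,\mathrm{Tr}\,\mathsf{cs}\,v+O(1). \tag{4.3}$$

Given $r$ points, let $\mathbf q=\bigoplus_jq_j$ act on $\mathbb C^r\otimes\mathbb C^n$. We identify an $r\times r$ matrix $R$ with $R\otimes1$ inside such products. For $R\ge0$ put
$$\Phi(R)=\log\det\big(1+\mathbf q^*(R-1)\mathbf q\big)-\tau\,\mathrm{Tr}(R-1).$$

**Lemma 4.1.** *Assume (4.1) at the $r$ points. There is $\kappa_0=\kappa_0(M,r)$ such that, if $\kappa\ge\kappa_0$ or if (4.2) also holds at these points, then*
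$$\Phi(R)\le C-c\sqrt\kappa\,\|R-1\|,$$
*with $C,c>0$ depending only on $M,r$.*

*Proof.* For $\kappa\ge\kappa_0$ and Hermitian $V$, (4.3) gives
$$\|\mathbf q^*V\mathbf q\|_2\ge\tfrac12\sqrt\kappa\,\|V\|. \tag{4.4}$$
Let $x=\|R-1\|\le1$. Since $\log(1+y)\le y-y^2/4$ on $[-1,1]$, we get $\Phi(R)\le C\sqrt\kappa\,x-\kappa x^2/16$. Concavity and $\Phi(1)=0$ handle $x>1$. For $\kappa<\kappa_0$, use Fischer's inequality $\Phi(R)\le\sum_j\phi_j(R_{jj})$ and (4.2). ∎

We shall repeatedly use the following elementary fact.

(∗) Let $x_n\to x$ and $y_n\to y$ in operator norm, with $\sup\|x_n\|_2<\infty$ and $y$ compact. Then $x_n\to x$ weakly in HS and in the Schatten class $S_3$. Also $x_ny_n\to xy$ and $y_nx_n\to yx$ in HS norm.

To prove the last claim, approximate $y$ by operators of finite rank.

**Lemma 4.2.** *Assume $\|b_n-b\|\to0$ and (1.4), with no restriction on $a,\beta,\gamma,k,\ell$. For each $t>0$, $\phi_n(t,\zeta)$ converges locally uniformly off $Z$. The limit is concave in $t$. Its slope at $t=\infty$ is $-\infty$ if $\gamma>0$ or $\mathrm{Tr}\,a=\infty$, and otherwise it is*
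$$\theta(\zeta)=\beta-\mathrm{Tr}\,a-2\Re\big(\ell(\zeta)-\mathrm{Tr}\,\mathsf{cs}\,b(\zeta)\big)+k(\zeta,\zeta).$$

*Proof.* By (∗), $q_n^*q_n-a_n\to q^*q-a$ in HS norm. Also
$$\mathrm{Tr}\,q_n^*q_n-\tau_n=\beta_n-2\Re\ell_n+\|b_n\|_2^2-\|\mathsf c_nb_n\|_2^2-\mathrm{Tr}\,Q_n^*Q_nv_n^*v_n .$$
The last two terms converge to the corresponding expressions in $a,b$. Denote the limit of the left side by $\beta(\zeta)$. Then
$$\phi_n(t,\zeta)\to\beta(\zeta)(t-1)+\log{\det}_2\big(1+(t-1)q^*q\big)-\tfrac\gamma2(t-1)^2 .$$
For $\gamma=0$ the slope at infinity is $\beta(\zeta)-\mathrm{Tr}\,q^*q$. Since $q-\mathsf c$ is HS, this is finite exactly when $\mathrm{Tr}\,a<\infty$, and then it equals $\theta(\zeta)$. ∎

### 4.2 Poles of the curve

**Lemma 4.3.** *Let $(g,b)$ be a curve of finite matrices, and let $g$ have $d$ zeros in a disc. There is an orthogonal projection $\Pi$ of corank at most $d$ such that $b\Pi$ is holomorphic in the disc. In particular, the coefficients of the principal parts of $b$ have rank at most $d$.*

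*Proof.* Near a pole $\zeta_*$ use the local Smith–McMillan form $b=E_1\,\mathrm{diag}((\zeta-\zeta_*)^{k_i})\,E_2$, with $E_1,E_2$ holomorphic and invertible. The number $\sum_i(k_i)_-$ is the largest pole order of a minor of $b$, so it is at most the order of $g$ at $\zeta_*$. Holomorphy of $bx$ at $\zeta_*$ imposes at most this many linear conditions on a constant vector $x$. ∎

The rank bound passes to infinite curves by truncation.

**Proposition 4.4.** *If models converge to a symbol, then for each compact $K$ there is $M$ such that, for large $n$, all points of $K$ with $g_n\ne0$ are $M$-admissible.*

*Proof.* Let $\Gamma$ be a circle which surrounds $K$ and avoids $Z$. On $\Gamma$ we have $\|b_n\|_2\le C$ and $|\ell_n|\le C\sqrt{\kappa_n}$, which gives (4.1).

For type (B), (4.2) on $\Gamma$ follows from Lemma 4.1 with $r=1$. For types (E) and (O) the slope in Lemma 4.2 is negative everywhere. By compactness of $\Gamma$ there is $t_1>1$ with $\phi_n(t_1,\zeta)\le-1$ on $\Gamma$ for large $n$. Since $\phi_n(1)=0$ and $\phi_n'(1)$ is bounded, concavity gives (4.2).

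We now pass inside $\Gamma$, dropping the index $n$. Let $d$ be the number of zeros of $g$ there, which is eventually constant. Let $\hat b=b\Pi$ be as in Lemma 4.3, and mark by a hat all quantities built from $\hat b$.

The orthogonal projections onto the graphs of $b$ and $\hat b$ differ by rank at most $2d$. The matrices $vv^*$, $vu$ and $qq^*$ are blocks of the first projection in fixed orthonormal bases. By interlacing,
$$\big|\|v\|_2^2-\|\hat v\|_2^2\big|\le2d,\quad |\mathrm{Tr}\,\mathsf{cs}(vu-\hat v\hat u)|\le2d,\quad |\phi(t)-\hat\phi(t)|\le2d\,|\log t| .$$

The functions $\|\hat b\|_2$, $|\mathrm{Tr}\,\mathsf{cs}\,\hat b|$ and $\hat\phi(t)+\log\det(1+\hat b^*\hat b)$ are subharmonic inside $\Gamma$. Their bounds therefore extend from $\Gamma$ to its interior. Since $\|v-vu\|_1\le\|v\|_2^2$ and $\|\hat b-\hat v\hat u\|_1\le\|\hat b\|_2^2$, this proves (4.1). It also proves (4.2) for $t\ge1/2$. For $t<1/2$, concavity gives $\phi(t)\le2\max(\phi(1/2),0)$. ∎

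### 4.3 Proof of Proposition 2.1 (a), (b)

Put $x=p+\tau^{-1/2}Gq$, so that $|f|^2=D|\det x|^2$. Since $0\le\sup\phi\le M$, Lemma 3.1 gives
$$0\le\mathbb E\log|\det x|^2+\tau\le M+2 .$$
This is (a).

Add to $x$ an independent term $\sqrt\delta\,G'q$, where $\tau^{-1}+\delta=(\tau-1/M)^{-1}$. Then $\delta\ge1/(M\tau^2)$. Apply the lower bound of Lemma 3.1 conditionally on $G$, with $t=\tau^{-2}$, and then the upper bound unconditionally:
$$\mathbb E\log\det(x^*x+\tau^{-2}q^*q)-M\le2+\sup_t\big[\phi(t)+t/M\big]-\tau\le2+M-\tau .$$
Hence $\mathbb E\log(1/W)\le2M+3$, which is (b). ∎

## 5 Integral representation of the ratios of determinants

Fix $r$ "bosonic" points $\zeta_1,\dots,\zeta_r$ and $r$ "fermionic" points $\zeta_{r+1},\dots,\zeta_{2r}$. Bold letters denote direct sums over the points, and the subscripts $B,F$ select the two groups. In this section $n$ is the size of the model. For an $r\times r$ matrix $E>0$ put
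$$\mathcal Z(E)=\mathbb E\,\frac{e^{-\mathrm{Tr}E/\tau}\prod_{j>r}|\det x_j|^2}{(\det E)^n\det\big(\mathbf x_B^*E^{-1}\mathbf x_B+\tau^{-2}\mathbf q_B^*\mathbf q_B\big)} .$$
Then
$$\mathcal Z(1)=\mathbb E\prod_{j>r}\frac{|f(\zeta_j)|^2}{D(\zeta_j)}\prod_{j\le r}\frac{D(\zeta_j)}{N(\zeta_j)} .$$
If the $q_j$ are invertible and $X_j=x_jq_j^{-1}$, the denominator in $\mathcal Z(E)$ equals $\det(\tau^{-2}E+\mathbf X_B\mathbf X_B^*)\prod_{j\le r}|\det q_j|^2$. So $\mathcal Z$ is decreasing in $E$.

To make all integrals absolutely convergent we average over $E$. Let $\chi$ be a smooth probability density on Hermitian matrices, with compact support in $\{E\ge1/2\}$. Put
$$J(\chi)=\int\chi(E)\mathcal Z(E)\,dE,\qquad \hat\chi(T)=\int\chi(E)e^{-\mathrm{Tr}ET}dE .$$
For $S>0$ and Hermitian $V$, every derivative of $\hat\chi$ at $S^{-1}+iV$ is
$$O\big(e^{-\frac12\mathrm{Tr}S^{-1}}(1+\|V\|)^{-m}\big)\quad\text{for all }m. \tag{5.1}$$

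We use the standard Berezin calculus [Ef]. Consider the $(r|r)$ supermatrices
$$\mathcal S=\begin{pmatrix}S&\alpha\\ \alpha'&U\end{pmatrix},\qquad \mathcal T=\begin{pmatrix}S^{-1}+iV&\vartheta\\ \vartheta'&U^{-1}R\end{pmatrix}. \tag{5.2}$$
Here $S>0$, $R>0$ and $V=V^*$ carry Lebesgue measure, $U$ carries Haar measure on $U(r)$, and the off-diagonal blocks consist of independent Grassmann variables. Write $\mathcal Y=\mathcal S\mathcal T-1$, and $\tilde{\mathbf y}=\mathcal S\mathbf y^*\mathcal S^{-1}$ for block-diagonal $\mathbf y$.

**Proposition 5.1.** *With a constant $c_r$ depending only on $r$,*
$$J(\chi)=c_r\int\hat\chi(\mathcal T_{BB})\,e^{-\mathrm{Tr}S}\,\Psi\;d\mathcal S\,d\mathcal T,\qquad \Psi=\frac{e^{\tau\,\mathrm{Str}\,\mathcal Y}}{\mathrm{Sdet}(1+\mathcal K)}, \tag{5.3}$$
*where*
$$1+\mathcal K=\tilde{\mathbf p}\mathbf p+\tilde{\mathbf q}(1+\mathcal Y)\mathbf q=\tilde{\mathbf u}\mathbf u+\tilde{\mathbf v}\mathbf v+(\tilde{\mathbf u}\mathsf c-\tilde{\mathbf v}\mathsf s)\,\mathcal Y\,(\mathsf c\mathbf u-\mathsf s\mathbf v).$$

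*Proof.* Assume first that the $q_j$ are invertible, and put $B_j=p_jq_j^{-1}$. Introduce vectors $\xi_j,\eta_j$ with $n$ components, commuting for $j\le r$ and anticommuting for $j>r$. Let $\hat\xi_{ij}=\sum_m\xi_{im}\bar\xi_{jm}$, and define $\hat\eta$ likewise. The ratio $\prod_{j>r}|\det X_j|^2/\det(\tau^{-2}E+\mathbf X_B\mathbf X_B^*)$ is the Gaussian superintegral of
$$\exp\Big\{-\tfrac1\tau\mathrm{Tr}\,E\hat\eta_{BB}-\tfrac1\tau\mathrm{Tr}\,\hat\xi_{BB}-\sum_j(\bar\eta_jX_j\xi_j-\bar\xi_jX_j^*\eta_j)\Big\}.$$
The expectation over $G$ replaces $X_j$ by $B_j$ and produces the factor $\exp(-\tau^{-1}\mathrm{Str}\,\hat\xi\hat\eta)$.

In the bosonic block, change the variable $E$ to $S=(E+\hat\xi_{BB})/\tau$. The terms of this block, together with $e^{-\mathrm{Tr}E/\tau}$, become $e^{-\mathrm{Tr}S-\mathrm{Tr}S\hat\eta_{BB}}$. Express $\chi(\tau S-\hat\xi_{BB})$ by Laplace inversion along $T\in S^{-1}+i\,\mathrm{Herm}$.

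Decouple the other three blocks by Hubbard–Stratonovich transformations. These use the Grassmann blocks of (5.2) and a complex $r\times r$ matrix $\Theta$, with $\mathcal S_{FF}=\Theta$ and $\mathcal T_{FF}=\Theta^*$. The resulting weight is
$$\hat\chi(T)\exp\{-\mathrm{Tr}S+\tau\,\mathrm{Str}\,\mathcal S\mathcal T-\mathrm{Str}\,\mathcal S\hat\eta-\mathrm{Str}\,\mathcal T\hat\xi\}.$$
The normalizing factors $\tau^{r^2}$, $\tau^{r^2}$ and $\tau^{-2r^2}$ cancel. For fixed $S$ all remaining integrals converge absolutely. Integration over the vectors gives
$$\mathrm{Sdet}^{-1}\begin{pmatrix}\mathcal S&\mathbf B\\-\mathbf B^*&\mathcal T\end{pmatrix},$$
which is a polynomial $\pi(\Theta,\Theta^*)$ in the fermionic blocks.

Write $\Theta=R^{1/2}U$, so that $d\Theta=\mathrm{const}\,dR\,dU$. The function $A\mapsto\int\pi(AU,U^{-1}A^{-1}R)\,dU$ is holomorphic on $GL_r(\mathbb C)$ and constant on $U(r)$, hence constant. So we may replace $(\Theta,\Theta^*)$ by $(U,U^{-1}R)$.

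Now $\mathcal S$ is invertible. Take the Schur complement and divide by $\mathrm{Sdet}\,\mathbf q^*\mathbf q$ to obtain (5.3). Singular $q_j$ follow by continuity at fixed $n$; Lemma 6.1 below supplies the domination. ∎

We record the structure of $\mathcal K$. With $L=\mathrm{diag}(\mathrm{Tr}\,\mathsf{cs}\,v_j)$,
$$\begin{gathered}\mathcal K=\mathcal Y\otimes a-\mathcal Y\,\mathsf{cs}\,\mathbf v-\tilde{\mathbf v}\,\mathsf{cs}\,\mathcal Y+\mathcal K_1,\\ \mathrm{Str}\,\mathcal K-\tau\,\mathrm{Str}\,\mathcal Y=\mathrm{Str}\,\mathcal Y(\beta-L-\tilde L)+\mathrm{Str}\,\mathcal K_1 .\end{gathered} \tag{5.4}$$
Every term of $\mathcal K_1$ contains $1-\mathbf u$, or $1-\tilde{\mathbf u}$, or both $\tilde{\mathbf v}$ and $\mathbf v$. Its trace norm is therefore controlled by (4.1). In particular, the parameter $\tau$, which may be much larger than any power of $\kappa$, enters only through $\beta$.

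## 6 Asymptotic behaviour of $J(\chi)$

### 6.1 A uniform bound on the integrand

By *coefficients* we mean coefficients in the Grassmann algebra. The *body* is the coefficient of $1$. Put $s=\max(\|S\|,\|S^{-1}\|)$.

**Lemma 6.1.** *Let all $2r$ points be $M$-admissible. Let $\mathcal S,\mathcal T$ be supermatrices with the same bodies as in (5.2), and let $\Lambda\ge2$ bound all coefficients of $\mathcal S$, $\mathcal S^{-1}$ and $\sqrt\kappa\,\mathcal Y$. Then all coefficients of $\Psi$ are bounded by*
$$C\Lambda^{C_r}\,\omega(V)\,e^{-c\sqrt\kappa\|R-1\|}.$$
*Here $\omega=(1+\|V\|^2/s^2)^{-\kappa/8}$ if $\kappa\ge\kappa_0$, and $\omega=1$ otherwise. The constants $C,c$ depend on $M,r$, and $C_r$ depends only on $r$.*

*Proof.* Call a quantity *tame* if its coefficients are $O(\Lambda^{C_r})$. By (4.1) and (5.4), $\mathcal K$ is tame in HS norm, and $\mathrm{Str}\,\mathcal K-\tau\,\mathrm{Str}\,\mathcal Y$ is tame. Let $K_B,K_F$ be the bodies of the diagonal blocks of $\mathcal K$.

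*Bosonic block.* We have
$$1+K_B=S(\mathbf N+i\mathbf q^*V\mathbf q),\qquad \mathbf N=\mathbf p^*S^{-1}\mathbf p+\mathbf q^*S^{-1}\mathbf q .$$
The matrix $\mathbf N$ is a compression of $S^{-1}\otimes1$, so $s^{-1}\le\mathbf N\le s$ and $\|(1+K_B)^{-1}\|\le s^2$. Jensen's inequality for this compression gives
$$\log\det\mathbf N\ge n\sum_j(\log S^{-1})_{jj}=-n\log\det S .$$
Therefore
$$|\det(1+K_B)|\ge\det\big(1+s^{-2}(\mathbf q^*V\mathbf q)^2\big)^{1/2}\ge1/\omega(V).$$
The last step uses (4.4), the bound $\|\mathbf q^*V\mathbf q\|\le\|V\|$ and concavity of the logarithm. The corresponding factor $e^{i\tau\mathrm{Tr}SV}$ has modulus one.

*Fermionic block.* We claim that for every complex matrix $\mathsf N$ with $\|\mathsf N\|_2\le(2+2\|K_F\|_2)^{-1}$,
$$\big|e^{-\tau\mathrm{Tr}(R-1)-\mathrm{Tr}\,\mathsf N}\det(1+K_F+\mathsf N)\big|\le Ce^{-c\sqrt\kappa\|R-1\|}. \tag{6.1}$$
Factor
$$1+K_F+\mathsf N=(1+K_F+\mathsf N_1)(1+\mathsf N),\qquad \mathsf N_1=-K_F\mathsf N(1+\mathsf N)^{-1}.$$
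Then $\|\mathsf N_1\|_1\le1$, and $\det(1+\mathsf N)e^{-\mathrm{Tr}\,\mathsf N}$ is bounded. Next, $1+K_F=A_1^*A_2$ with
$$A_1=\begin{pmatrix}R^{1/2}U\mathbf qU^*\\U\mathbf pU^*\end{pmatrix},\qquad A_2=\begin{pmatrix}R^{1/2}\mathbf q\\\mathbf p\end{pmatrix}.$$
The Cauchy–Schwarz inequality for determinants gives
$$|\det(A_1^*A_2+\mathsf N_1)|^2\le\det(A_1^*A_1+|\mathsf N_1^*|)\,\det(A_2^*A_2+|\mathsf N_1|).$$
For Hermitian $K\ge-1$ and $E\ge0$ we have
$$\log\det(1+K+E)\le2\log\det\big(1+\tfrac12(K+E)\big)\le2\log\det(1+\tfrac12K)+2\,\mathrm{Tr}E .$$
So the left side of (6.1) is at most $C\exp\{\Phi(\frac{1+R}2)+\Phi(\frac{1+U^*RU}2)\}$. Lemma 4.1 proves the claim.

*Nilpotent terms.* Define
$$\mathsf N=\mathcal K_{FF}-K_F-\mathcal K_{FB}(1+\mathcal K_{BB})^{-1}\mathcal K_{BF}.$$
It is even, nilpotent and tame in HS norm. We have
$$\Psi=\frac{e^{i\tau\mathrm{Tr}SV}}{\det(1+K_B)}\cdot\Big[e^{-\tau\mathrm{Tr}(R-1)-\mathrm{Tr}\,\mathsf N}\det(1+K_F+\mathsf N)\Big]\cdot e^{\mathcal E}.$$
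Here $\mathcal E$ is the nilpotent part of $\tau\,\mathrm{Str}\,\mathcal Y-\mathrm{Str}\,\mathcal K$ plus finitely many traces of products containing at least two tame HS factors. So $e^{\mathcal E}$ is tame.

In the bracket, replace the even Grassmann monomials of $\mathsf N$ by complex variables. Cauchy's estimates and (6.1) bound the resulting Taylor coefficients. This completes the proof. ∎

### 6.2 Proof of Proposition 2.1 (c)

All points are $M$-admissible by Proposition 4.4. Fix $\kappa_0$ large in terms of $M$ and $C_r$.

If $\kappa<\kappa_0$, Lemma 6.1 and (5.1) give an integrable majorant for (5.3), independent of $n$. The same holds for any fixed upper bound on $\kappa$.

Let $\kappa\ge\kappa_0$. Insert a smooth cutoff in $R$ which equals $1$ for $\|R-1\|\le1/4$ and vanishes for $\|R-1\|\ge1/2$. By Lemma 6.1 the error is $O(\kappa^Ce^{-c\sqrt\kappa})$. For fixed $\mathcal S$ substitute
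$$\mathcal T=\mathcal S^{-1}+\kappa^{-1/2}\mathcal T',\qquad \mathcal T'=\begin{pmatrix}iV'&\vartheta\\\vartheta'&U^{-1}R'\end{pmatrix}. \tag{6.2}$$
This is a translation by nilpotents followed by a dilation. The translation preserves the integral, because the integrand is smooth, compactly supported in $R$ and rapidly decreasing in $V$. The dilation acts on $2r^2$ even and $2r^2$ odd variables, so its Berezinian is $1$.

Now $\sqrt\kappa\,\mathcal Y=\mathcal S\mathcal T'$, so we can take $\Lambda$ polynomial in $s,\|V'\|,\|R'\|$. By Lemma 6.1 and (5.1), the coefficients of the new integrand are at most
$$C(s+\|V'\|+\|R'\|)^{C'_r}\,e^{-\mathrm{Tr}S-\frac12\mathrm{Tr}S^{-1}}\Big(1+\frac{\|V'\|^2}{\kappa_0s^2}\Big)^{-\kappa_0/8}e^{-c\|R'\|}.$$
This majorant is integrable and independent of $n$.

In both cases $J(\chi)\le C$. Choose $\chi$ supported in $\{E\le1\}$, so that $\mathcal Z(1)\le J(\chi)$. Taking all bosonic points equal to $\omega$ and all fermionic points equal to $\zeta$ gives (c). ∎

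### 6.3 Proof of Proposition 2.1 (d)

Let $\zeta_{r+j}=\zeta_j\notin Z$, so that $\mathcal Z(1)=\mathbb E\prod W(\zeta_j)$.

Let $W^{(y)}$ be defined as $W$, with $1/\tau$ and $\tau^{-2}$ in $N$ multiplied by $y$. The function $-\log W^{(y)}$ is concave and increasing in $y$, and vanishes at $y=0$. Hence
$$W^{1+\delta}\le W^{(1+\delta)}\le W^{(1-\delta)}\le W^{1-\delta}.$$
If $\chi$ is supported in $\|E-1\|\le\delta$, then $|J(\chi)-\mathcal Z(1)|\le Cr\delta$ uniformly in $n$. So it suffices to find $\lim J(\chi)$ for fixed $\chi$. By the majorants of Subsection 6.2, we only need the pointwise limit of $\Psi$.

Since the two groups of points coincide, $\mathrm{Sdet}\,\mathbf u=1$. We may therefore replace $(\mathbf u,\mathbf v)$ by $(1,\mathbf b)$ in $\mathcal K$. Then (5.4) holds with
$$L=\mathrm{diag}\,\ell(\zeta_j),\qquad \mathcal K_1=\tilde{\mathbf b}\big(1+\mathcal Y\otimes(1-a)\big)\mathbf b .$$
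Introduce the regularized superdeterminants
$$\mathrm{Sdet}_3(1+\mathcal K)=\mathrm{Sdet}\big((1+\mathcal K)e^{-\mathcal K+\mathcal K^2/2}\big),\qquad \mathrm{Sdet}_2=\mathrm{Sdet}_3\cdot e^{-\frac12\mathrm{Str}\,\mathcal K^2}.$$
The inverse of $\mathrm{Sdet}_3$ is continuous with respect to $\mathcal K\in S_3$ as long as $(1+K_B)^{-1}$ stays bounded, which it does here. Finally, with $\epsilon_i=1$ for $i\le r$ and $\epsilon_i=-1$ for $i>r$, put
$$[k]_{\mathcal S,\mathcal T}=\sum_{i,j}\epsilon_i\,\mathcal S_{ij}\mathcal T_{ji}\,k(\zeta_i,\zeta_j).$$

**Types (E) and (O).** Let $\mathcal K$ and $\mathcal K_1$ be built from the symbol. By (∗),
$$\mathcal K^{(n)}=\mathcal K+\mathcal Y\otimes(a_n-a)+o(1)$$
in HS norm. The difference $a_n-a$ tends to zero in $S_3$ and weakly in HS, and $\|a_n-a\|_2^2\to\gamma$. Thus $\mathcal K^{(n)}\to\mathcal K$ in $S_3$, and
$$\mathrm{Str}(\mathcal K^{(n)})^2\to\mathrm{Str}\,\mathcal K^2+\gamma\,\mathrm{Str}\,\mathcal Y^2,\qquad \mathrm{Str}\,\mathcal K_1^{(n)}\to\mathrm{Str}\,\mathcal K_1+[k]_{\mathcal S,\mathcal T}.$$
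Dominated convergence gives
$$\lim J(\chi)=c_r\int\hat\chi(\mathcal T_{BB})\,\frac{\exp\big\{-\mathrm{Tr}S+\frac\gamma2\mathrm{Str}\,\mathcal Y^2-\mathrm{Str}\,\mathcal Y(\beta-L-\tilde L)-\mathrm{Str}\,\mathcal K_1-[k]_{\mathcal S,\mathcal T}\big\}}{\mathrm{Sdet}_2(1+\mathcal K)}\,d\mathcal S\,d\mathcal T. \tag{6.3}$$

**Type (B).** Use the variables (6.2) and put $\mathcal Y'=\mathcal S\mathcal T'$. Pass to a subsequence on which $\beta_n/\sqrt{\kappa_n}\to\beta'$ and $L_n/\sqrt{\kappa_n}\to L'$. Since $\|a_n\|\le1$ and $\mathrm{Tr}\,a_n^2/\kappa_n\to1$, we have $\mathcal K^{(n)}\to\tilde{\mathbf b}\mathbf b$ in $S_3$. Moreover, by (1.3),
$$\mathrm{Str}(\mathcal K^{(n)})^2\to\mathrm{Str}(\tilde{\mathbf b}\mathbf b)^2+\mathrm{Str}\,\mathcal Y'^2,\qquad \mathrm{Str}\,\mathcal K^{(n)}_1\to\mathrm{Str}\,\tilde{\mathbf b}\mathbf b+[k]_{\mathcal S,\mathcal S^{-1}}-\mathrm{Str}\,L'\tilde L' .$$
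With $\mathcal J=\beta'-L'-\tilde L'$, it follows that
$$\Psi\to\frac{\exp\big\{-[k]_{\mathcal S,\mathcal S^{-1}}+\mathrm{Str}\,L'\tilde L'+\frac12\mathrm{Str}\,\mathcal Y'^2-\mathrm{Str}\,\mathcal Y'\mathcal J\big\}}{\mathrm{Sdet}(1+\tilde{\mathbf b}\mathbf b)} .$$

The integral over $\mathcal T'$ is Gaussian. Its quadratic form has the negative definite body $-\frac12\mathrm{Tr}(SV')^2-\frac12\mathrm{Tr}R'^2$. Completing the square gives $\mathsf m(\mathcal S)e^{-\frac12\mathrm{Str}\,\mathcal J^2}$, where
$$\mathsf m(\mathcal S)=\int e^{\frac12\mathrm{Str}(\mathcal S\mathcal T')^2}d\mathcal T'$$
depends only on $\mathcal S$. Because the two groups of points coincide, all powers of $L'$ and of $\tilde L'$ have supertrace zero. Hence $\frac12\mathrm{Str}\,\mathcal J^2=\mathrm{Str}\,L'\tilde L'$, and both $\beta'$ and $L'$ cancel:
$$\lim J(\chi)=c_r\int\hat\chi\big((\mathcal S^{-1})_{BB}\big)\,\frac{\exp\{-\mathrm{Tr}S-[k]_{\mathcal S,\mathcal S^{-1}}\}}{\mathrm{Sdet}(1+\tilde{\mathbf b}\mathbf b)}\,\mathsf m(\mathcal S)\,d\mathcal S. \tag{6.4}$$
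The right sides of (6.3) and (6.4) depend only on the symbol. This proves (d). ∎

## 7 Proof of Theorem 1.2

### 7.1 Compactness

By Theorem 1.1, part (i) follows once we represent a subsequence of $(\Xi_n)$ by convergent models.

**Choice of the models.** Put $B_n=\sqrt n(A_n-z_n-\varepsilon_n\zeta)$ and $\mathcal U_n=\mathbb E\log|\det(B_n+G)|^2$. By (1.5), the measures $\Delta\mathcal U_n=4\pi\,\mathbb E\,\Xi_n$ are locally bounded.

Subtract local logarithmic potentials and approximate the harmonic remainders by polynomials. Along a subsequence this gives polynomials $\pi_n$ such that $\mathcal U_n-2\Re\pi_n$ is locally uniformly bounded above and converges almost everywhere to a finite limit. Fix a point of convergence $\zeta_0$.

Let $\tau_n$ be the largest $t$ at which $\log\det(B_n(\zeta_0)^*B_n(\zeta_0)+t)-t$ equals its maximum over $t\ge0$ minus $1$. The slope of this function is at least $-1$, so $\tau_n\ge1$. Form the model (1.2), multiply $g_n$ by $e^{-\pi_n}$, and normalize it by $g_n(\zeta_0)=1$.

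By construction $\sup_t\phi_n(t,\zeta_0)=1$, and the supremum is attained in $[0,1)$. Therefore $\beta_n=\phi_n'(1,\zeta_0)\le-1$. By Lemma 3.1, the function $\log D_n+\sup_t\phi_n$ differs from $\mathcal U_n-2\Re\pi_n$ by a constant plus $O(1)$. Evaluating at $\zeta_0$ shows that this constant is bounded. Hence
$$\log D_n+\sup_t\phi_n(t,\cdot)\le C\quad\text{locally uniformly.} \tag{7.1}$$

**Bounds.** Since $\sup\phi_n\ge0$, we get $|g_n|^2(1+\|b_n\|_2^2)\le D_n\le C$. Along a subsequence $g_n\to g$, with $g(\zeta_0)=1$. Locally uniformly off $Z$ we then have $\|b_n\|_2\le C$ and $\sup_t\phi_n\le C$.

For $|y|\le1/2$,
$$\phi_n(1+y)\ge y\,(\mathrm{Tr}\,q_n^*q_n-\tau_n)-Cy^2\kappa_n .$$
Take $y=\pm1/(2\sqrt{\kappa_n})$ and use (4.3). This gives $|\beta_n|\le C\sqrt{\kappa_n}$ and $|\Re\ell_n|\le C\sqrt{\kappa_n}$. The set $\mathbb C\setminus Z$ is connected and $\ell_n(\zeta_0)=0$. So the holomorphic functions $\ell_n/\sqrt{\kappa_n}$ are locally bounded there.

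**Extraction of the limit.** We may assume that $\kappa_n$ is bounded or tends to infinity. Let $x_{n,i}$, $i\ge1$, list the values of $b_n$ on a countable dense subset of $\mathbb C\setminus Z$. Include $a_n$ in the list if $\kappa_n$ is bounded. Choose $M_i$ with $\|x_{n,i}\|_2\le M_i$ for $n\ge n_i$, where $n_i\to\infty$. The positive matrix
$$\sum_{i:\,n_i\le n}2^{-i}M_i^{-2}\big(x_{n,i}^*x_{n,i}+x_{n,i}x_{n,i}^*\big)$$
has trace at most $2$. Conjugate the model so that this matrix is diagonal with decreasing entries. Then $x_{n,i}$ is within $C_i/\sqrt m$, in operator norm, of its upper-left $m\times m$ corner.

A diagonal argument and equicontinuity now give $\|b_n-b\|\to0$ locally uniformly off $Z$. When $\kappa_n$ is bounded they also give $\|a_n-a\|\to0$. The bound $D_n\le C$ shows that $(g,b)$ is a curve.

By Montel's theorem we may also assume that $\ell_n/\sqrt{\kappa_n}$ converges, and that
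$$\mathrm{Tr}\,b_n(\omega)^*b_n(\zeta)-\mathrm{Tr}\,b(\omega)^*b(\zeta)\to k'(\zeta,\omega).$$
The kernel $k'$ is positive semidefinite, since it is also the limit of the Gram kernels of $b_n-b$.

**Behaviour at $Z$.** Near $\zeta_*\in Z$, Lemma 4.3 writes $b_n$ as $b_n\Pi_n$ plus a matrix of rank at most $d$. The maximum principle gives $\|b_n\Pi_n\|_2\le C$. Let $s_i$ denote singular values. Then, near $\zeta_*$,
$$k'(\zeta,\zeta)=\lim_m\lim_n\sum_{i>m}s_i(b_n(\zeta))^2\le\limsup_n\|b_n\Pi_n\|_2^2\le C .$$
So the singularities of $k'$ are removable.

For $j\ge0$, the integrals $\oint(\zeta-\zeta_*)^jb_n\,d\zeta$ over a small circle have rank at most $d$. They converge in operator norm, hence in trace norm.

**The three types.** If $\kappa_n\to\infty$, the last observation shows that $\lambda=\lim\ell_n/\sqrt{\kappa_n}$ is entire. Then (1.3) holds with $k=k'+\lambda(\zeta)\overline{\lambda(\omega)}$, and the limit has type (B).

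If $\kappa_n$ is bounded, (1.4) holds along a subsequence with $k=k'$. The same observation shows that $\ell$ has the required principal parts. If $\gamma>0$ or $\mathrm{Tr}\,a=\infty$, the limit has type (E).

In the remaining case, the slope $\theta$ of Lemma 4.2 is subharmonic on all of $\mathbb C$, and $\theta\le0$ by (7.1). By Liouville's theorem $\theta$ is constant. Since $\Delta\theta=4\sum|h_j'|^2$ and $b_n(\zeta_0)=0$, we obtain $k=0$ and then $\ell=\mathrm{Tr}\,\mathsf{cs}\,b$. As $\beta\le-1$, the limit has type (O). ∎

### 7.2 Every symbol is a limit of models

This construction does not use Theorem 1.1. We may assume that $a$, if present, is diagonal. Let $a^{[m]},b^{[m]}$ be the upper-left $m\times m$ corners. For $m'>m$ let $\Omega$ be the $m'\times m'$ diagonal matrix of all $m'$-th roots of unity, and put
$$b'=\frac1{\sqrt{m'}}\sum_{j=0}^mh_j\,\Omega^j,$$
with $h_0$ chosen below. Then
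$$\mathrm{Tr}\,b'(\omega)^*b'(\zeta)=\sum_{j=0}^mh_j(\zeta)\overline{h_j(\omega)},\qquad \mathrm{Tr}\,b'=\sqrt{m'}\,h_0 .$$
Keep the function $g$ and let $m\to\infty$. Take $m'=m'(m)$ so large that $\|b'\|\to0$ locally uniformly.

*Type (O).* Use $a^{[m]}$, $b^{[m]}$ and $\tau=\mathrm{Tr}\,a-\beta$.

*Type (B).* Use $h_0=0$, the matrix function $b^{[m]}\oplus b'$, $a=1$ and $\tau=m+m'$. Thus $\Xi_\sigma$ is the limit of the zeros of
$$g\det\big(G+\sqrt{m+m'}\,(b^{[m]}\oplus b')\big).$$

*Type (E).* The principal parts of $\ell^{[m]}=\mathrm{Tr}(\mathsf{cs}\,b)^{[m]}$ converge to those of $\ell$. So there are polynomials $\pi_m$ with $\ell^{[m]}+\pi_m\to\ell$ locally uniformly off $Z$. Put
$$\delta=\sqrt{(\gamma+1/m)/m'},\qquad h_0=\frac{\pi_m}{\sqrt{\delta(1-\delta)m'}},$$
with $m'$ so large that $h_0\to0$ and $\delta m'\to\infty$. Use $a^{[m]}\oplus\delta\cdot1_{m'}$, $b^{[m]}\oplus b'$ and $\tau=\mathrm{Tr}\,a^{[m]}+\delta m'-\beta$.

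In each case (1.3) or (1.4) follows directly from the two trace identities above.

### 7.3 Every model is a limit of deformed Ginibre matrices

Fix a model and a disc. We approximate its zero process in the disc, both in law and in mean. Part (ii) of Theorem 1.2 then follows from Subsection 7.2, Theorem 1.1 and a diagonal argument.

Each step below approximates $f$, up to a deterministic zero-free factor, by polynomials of fixed degree in Gaussian variables. Their coefficients converge locally uniformly in $\zeta$. The zeros converge by Hurwitz's theorem, and their mean measures converge by the continuity of $\mathbb E\log|\cdot|$.

First shift $G$ by a small generic constant matrix, so that $\det P\not\equiv0$. Then
$$f=\tilde g\det(1+G\mathsf R),\qquad \tilde g=g\det P,\quad \mathsf R=\tau^{-1/2}QP^{-1}.$$
The product of $\tilde g$ and any minor of $\mathsf R$ is entire.

We use Kalman's realization theorem [Ka]. A rational matrix function vanishing at infinity can be written as $\mathcal C(A_0-\zeta)^{-1}\mathcal B$, where the algebraic multiplicity of each eigenvalue of $A_0$ is the largest pole order of a minor at that point. This order depends only on the principal part.

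Keep the principal parts of $\mathsf R$ in the disc. Approximate the holomorphic remainder by Riemann sums of its Cauchy integral over a slightly larger circle. Realize the resulting rational function, and add uncoupled diagonal entries to $A_0$ so that $\det(A_0-\zeta)$ and $\tilde g$ have the same zeros in the disc. It remains to approximate
$$\det(A_0-\zeta)\det\big(1+G\,\mathcal C(A_0-\zeta)^{-1}\mathcal B\big). \tag{7.2}$$

For small $\delta>0$ put
$$A=\begin{pmatrix}\delta^{-1}&\delta^{-3/2}\mathcal C&0\\0&A_0&\delta^{-3/2}\mathcal B\\0&0&\delta^{-1}\end{pmatrix}.$$
As $\delta\to0$, the $(1,3)$ block of $\delta(A-\zeta)^{-1}$ tends to $\mathcal C(A_0-\zeta)^{-1}\mathcal B$, and all other blocks tend to zero. Divide $\det(A-\zeta+\delta G)$ by the appropriate power of $\delta^{-1}-\zeta$. The quotient converges to (7.2), with $G$ replaced by its $(3,1)$ block. The convergence holds off the spectrum of $A_0$, and hence everywhere by the maximum principle.

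The size $n$ of $A$ can be made arbitrarily large by enlarging the first block and adding zero rows to $\mathcal C$. Finally take $A_n=A/(\delta\sqrt n)$, $z_n=0$ and $\varepsilon_n=1/(\delta\sqrt n)$. ∎

## 8 Examples

**Proof of Corollary 1.3.** Write $\mathbf F=\sum_{j\ge0}\varphi_jG_j$, with entire functions $\varphi_j$, $\varphi_0\not\equiv0$, and independent $m\times m$ Gaussian matrices $G_j$. Split $\ell^2$ into blocks of size $m$, indexed by $j\ge0$.

Let $a$ be the projection onto block $0$, and take $g=\varphi_0^m$ and $\beta=m-1$. Let $b$ have the blocks $-(\varphi_j/\varphi_0)1_m$ in the positions $(j,0)$, $j\ge1$, and zeros elsewhere. Then $D=(\sum|\varphi_j|^2)^m$, and we have a symbol of type (O). For its truncation to the blocks $j\le l$, formula (1.1) gives $\det\sum_{j\le l}\varphi_jG_j$. So $\Xi_\sigma$ is the zero process of $\det\mathbf F$, and Theorem 1.2(ii) applies. ∎

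The next two examples show how a symbol is read off from $A_n$. Put $\tau=nx^2$, $\zeta_0=0$, $A=A_n-z_n$, $\varepsilon=\varepsilon_n$ and
$$\mathsf G=(AA^*+x^2)^{-1},\qquad\tilde{\mathsf G}=(A^*A+x^2)^{-1},\qquad\mathsf K=A^*\mathsf G .$$
Up to constant unitary factors, (1.2) gives $a=x^2\mathsf G$ and
$$b=-\varepsilon x\zeta\,\mathsf G^{1/2}(1-\varepsilon\zeta\mathsf K)^{-1}\tilde{\mathsf G}^{1/2},\qquad \ell=-\varepsilon x^2\zeta\,\mathrm{Tr}\,\mathsf K\mathsf G(1-\varepsilon\zeta\mathsf K)^{-1}. \tag{8.1}$$
The function $g$ is proportional to $\det(1-\varepsilon\zeta\mathsf K)$. If $\varepsilon\|\mathsf K\|\to0$, we can normalize it so that $g_n\to1$.

**The Ginibre process.** Suppose $x>0$ solves $\mathrm{tr}_n\mathsf G=1$, so that $\beta=0$, and choose
$$\varepsilon^{-2}=x^2\,\mathrm{Tr}\,\mathsf G\tilde{\mathsf G}+\frac{|\mathrm{Tr}\,A^*\mathsf G^2|^2}{\mathrm{Tr}\,\mathsf G^2}.$$
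This is $\pi n$ times the finite-$n$ version of the density in [Sa]. Assume that $x^2\|\mathsf G\|_2\to\infty$ and $\varepsilon^2\|\mathsf G\|_2\to0$. Then $\kappa\to\infty$ and $\varepsilon/x\to0$.

Since $\mathsf K^*\mathsf K\le\mathsf G$, the terms of (8.1) which are nonlinear in $\zeta$ contribute $O(\varepsilon^2\|\mathsf G\|_2)$ to $\|b\|_2$ and to $\ell/\sqrt\kappa$. So the models converge to the bulk symbol $g=1$, $b=0$, $k=\zeta\bar\omega$. The case $A=0$ is included, which identifies the limit as the infinite Ginibre process.

**Critical edges.** Let $\|A\|$ and $\|A^{-1}\|$ be bounded, with $\mathrm{tr}_n(AA^*)^{-1}=1$ and $\mathrm{tr}_nA^{-2}(A^*)^{-1}=0$. These are the conditions of [CEJ], without normality. Take $x=\varepsilon=n^{-1/4}$. Then (8.1) gives the edge symbol with $a=b=0$, $g=1$ and
$$\gamma=-\beta=\lim\mathrm{tr}_n(AA^*)^{-2},\qquad k=\zeta\bar\omega\,\lim\mathrm{tr}_nA^{-2}(A^*)^{-2},\qquad\ell=-\zeta^2\lim\mathrm{tr}_nA^{-3}(A^*)^{-1},$$
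whenever these limits exist. The local statistics therefore depend only on these three numbers.

## References

[ASS] I. Afanasiev, M. Shcherbina, T. Shcherbina, *Universality of the second correlation function of the deformed Ginibre ensemble*, arXiv:2405.00617.

[BC] C. Bordenave, M. Capitaine, *Outlier eigenvalues for deformed i.i.d. random matrices*, Comm. Pure Appl. Math. 69 (2016).

[BZ] A. Basak, O. Zeitouni, *Outliers of random perturbations of Toeplitz matrices with finite symbols*, arXiv:1905.10244.

[CCEJ] A. Campbell, G. Cipolloni, L. Erdős, H. C. Ji, *On the spectral edge of non-Hermitian random matrices*, arXiv preprint (2024).

[CEJ] G. Cipolloni, L. Erdős, H. C. Ji, *Non-Hermitian spectral universality at critical points*, arXiv:2409.17030.

[Ef] K. Efetov, *Supersymmetry in Disorder and Chaos*, Cambridge University Press, 1997.

[FK] Y. V. Fyodorov, B. A. Khoruzhenko, *On absolute moments of characteristic polynomials of a certain class of complex random matrices*, arXiv:math-ph/0602032.

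[FS] Y. V. Fyodorov, H.-J. Sommers, *Random matrices close to Hermitian or unitary: overview of methods and results*, J. Phys. A 36 (2003).

[Ka] T. Kailath, *Linear Systems*, Prentice-Hall, 1980, Chapter 6.

[Kr] M. Krishnapur, *From random matrices to random analytic functions*, arXiv:0711.1378.

[LZ1] D.-Z. Liu, L. Zhang, *Critical edge statistics for deformed GinUEs*, arXiv:2311.13227.

[LZ2] D.-Z. Liu, L. Zhang, *Phase transition of eigenvalues in deformed Ginibre ensembles*, arXiv:2204.13171.

[MO] A. Maltsev, M. Osman, *Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries*, arXiv:2310.11429.

[NV] S. Nonnenmacher, M. Vogel, *Local eigenvalue statistics of one-dimensional random non-selfadjoint pseudo-differential operators*, arXiv:1711.05850.

[Os] M. Osman, *Bulk universality for sparse complex non-Hermitian random matrices*, arXiv:2508.03631.

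[OV] G. Olshanski, A. Vershik, *Ergodic unitarily invariant measures on the space of infinite Hermitian matrices*, Amer. Math. Soc. Transl. Ser. 2, 175 (1996).

[Pi] D. Pickrell, *Mackey analysis of infinite classical motion groups*, Pacific J. Math. 150 (1991).

[Sa] R. Sarapin, *Limiting eigenvalue distribution of the general deformed Ginibre ensemble*, J. Stat. Phys. (2025), arXiv:2409.02314.

[Sn] P. Śniady, *Random regularization of Brown spectral measure*, J. Funct. Anal. 193 (2002).

[SS] M. Shcherbina, T. Shcherbina, *The least singular value of the general deformed Ginibre ensemble*, J. Stat. Phys. 189 (2022).

[TV] T. Tao, V. Vu, with an appendix by M. Krishnapur, *Random matrices: universality of ESDs and the circular law*, Ann. Probab. 38 (2010).

[Zha] L. Zhang, *Bulk universality for deformed GinUEs*, arXiv:2403.16120.

[Zho] P. Zhong, *Brown measure of the sum of an elliptic operator and a free random variable in a finite von Neumann algebra*, arXiv preprint (2021).
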